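\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sf}{\mathfrak S}
\newcommand{\Af}{\mathfrak A}
\newcommand{\Prob}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}

\title{Exponential sums over a fixed prime field and their Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Chavdarov's theorem in which the finite field is fixed and the degree grows. For every odd prime $p$, almost all $L$-functions of characters of maximal order modulo the square of a prime of $\F_p[t]$ have the full symmetric group as Galois group. This holds as the degree $d\not\equiv0,1\pmod p$ of the prime grows outside a set of density zero. The auxiliary primes of the large sieve for Frobenius are replaced by the primes above $p$.
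\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mixed exponential sums and their $L$-functions}

Fix an odd prime $p$. Let $A=\F_p[t]$, let $A_a$ be the set of monic polynomials of degree $a$, and let $\Pc_a\subset A_a$ consist of the irreducible ones. For $Q\in\Pc_d$, write $\F_Q=A/Q$, let $\theta\in\F_Q$ be the class of $t$, and put $N=p^d-1$. We study the sums
\begin{equation}\label{eq:sum}
\sum_{x\in\F_p}\xi(\theta+x)\,\zeta_p^{\tr(\rho/(\theta+x))},
\end{equation}
where $\xi$ is a character of $\F_Q^\times$ of order $N$, $\rho\in\F_Q^\times$, and $\tr:\F_Q\to\F_p$ is the trace.

\subsubsection{Dirichlet characters}
The formula
\[\chi(f)=\xi(f(\theta))\,\zeta_p^{\tr(\rho f'(\theta)/f(\theta))}\qquad(Q\nmid f)\]
parametrizes the characters modulo $Q^2$ of maximal order, namely $pN$. They are primitive and nontrivial on $\F_p^\times$. By Weil's theorem (see \cite{Ros02}),
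\[L(\chi,u)=\sum_{f\text{ monic}}\chi(f)u^{\deg f}=\prod_{i=1}^n(1-\alpha_iu),\qquad n=2d-1,\]
where all the conjugates of the $\alpha_i$ have modulus $\sqrt p$. The sum \eqref{eq:sum} is $-\sum\alpha_i$, and the $\alpha_i$ also determine its analogues over the extensions of $\F_p$. Likewise, $L(\xi,u)$ has $d-1$ inverse roots, all of modulus $\sqrt p$.

\subsubsection{Galois groups}
The coefficients of $L(\chi,u)$ are integers of $K=\Q(\zeta_{pN})$. Let $G(\chi)\le\Sf_n$ be its Galois group over $K$. The characters $\xi$ are conjugate over $\Q(\zeta_p)$, so this permutation group depends only on $(Q,\rho)$. We write $\Prob$ for the uniform probability on such pairs with $\deg Q=d$.

\subsection{Generic maximality}
An $L$-function drawn from a family with large monodromy is expected to have the largest Galois group that its symmetries allow. Our aim is to prove this for the family above, with $p$ fixed and $d\to+\infty$.

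\subsubsection{Large finite fields}
For zeta functions of curves of genus $g$ over $\F_q$ with $q\to+\infty$, maximality is a theorem of Chavdarov \cite{Cha97}. Orthogonal families were treated by Katz \cite{Kat12}. Kowalski's large sieve for Frobenius \cite{Kow06} makes Chavdarov's theorem quantitative, with a saving of the form $q^{-c/g^2}$, and leads to generic linear independence of the zeros \cite{Kow08}.

Perret-Gentil adapted this sieve to exponential sums with values in cyclotomic fields \cite{PG17}, and then to the roots of their $L$-functions \cite{PG19}. For Kloosterman sums of rank $n$ over $\F_{p^e}$, the estimates of \cite{PG17} need $e\gg n^2$. In all these works, the ground field has to grow with the degree of the $L$-function.

\subsubsection{Fixed finite fields}
This regime is the closer analogue of families over number fields, and much less is known about it. Even central non-vanishing for almost all imaginary quadratic characters was obtained only recently, for $q\equiv1\pmod 8$, by Koymans, Pagano and Shusterman \cite{KPS26}, after \cite{ELS20}. We know of no published result that determines the Galois group of almost every member of such a family.

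\subsubsection{Results}

\begin{theorem}\label{thm:main}
Let $p$ be an odd prime. There is a set $\Dc$ of positive integers, of natural density $1$, such that
\[\Prob\big(G(\chi)=\Sf_{2d-1}\big)\to1\]
when $d\to+\infty$ in $\Dc$ with $d\not\equiv0,1\pmod p$. Without the congruence condition, $\Prob\big(G(\chi)\ge\Af_{2d-1}\big)\to1$ when $d\to+\infty$ in $\Dc$.
\end{theorem}

\begin{corollary}\label{cor:LI}
Write $\alpha_j=\sqrt p\,e^{2\pi i\vartheta_j}$. With probability tending to $1$ as $d\to+\infty$ in $\Dc$:
\begin{enumerate}
\item the monomials $\alpha_1^{a_1}\cdots\alpha_{n-2}^{a_{n-2}}$ with $0\le a_j\le n-j$ are linearly independent over $\Q^{\mathrm{ab}}$;
\item if $p\ge5$, then $1,\vartheta_1,\dots,\vartheta_n$ are linearly independent over $\Q$.
\end{enumerate}
\end{corollary}

Part of the argument works in every large degree, for all $\rho$ at once.

\begin{proposition}\label{prop:small}
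Let $0<\eps<1$. For all but $O_{p,\eps}(p^{(1-\eps/4)d})$ primes $Q\in\Pc_d$, none of the polynomials $L(\chi,u)$ has a factor over $K$ of degree between $1$ and $(1-\eps)d$.
\end{proposition}

\begin{remarks}~
\begin{enumerate}
\item For random integer polynomials of bounded height and large degree, reduction modulo primes gives the Galois group only up to the alternative $\Af_n$ or $\Sf_n$ \cite{BSK20}. Here ramification settles that alternative.
\item We expect Theorem \ref{thm:main} to hold without any restriction on $d$, but do not prove this. The set $\Dc$ is needed only for Lemma \ref{lem:adm}. We obtain no rate of convergence.
\item The method requires many primes above $p$ in the coefficient field. It does not reach hyperelliptic curves, nor the question on Kloosterman sums over $\F_p$ raised in \cite[Section 5.1]{PG17}.
\end{enumerate}
\end{remarks}

\subsection{Strategy}
The primes of $K$ above $p$ are indexed by integers $k$ coprime to $N$. Modulo such a prime, $L(\chi,u)$ becomes the reduction modulo $Q$ of the Carlitz--Goss polynomial $Z_k(u)=\sum_ff^ku^{\deg f}$. For suitable $k$, the next $p$-adic digit reveals Eisenstein factors of large degree. Once $L(\chi,u)$ is known to be irreducible, the resulting inertia groups force maximality.

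Irreducibility is the main difficulty. The leading coefficient of a factor is a Weil number in a cyclotomic field, so its residues depend multiplicatively on $k$. A linear relation between exponents then forces $Q$ to divide a certain nonzero polynomial. This is a rare event provided that the exponents are much smaller than $N$. We find such exponents by a sparsity argument if the factor has degree at most $(1-\eps)d$, and by a sieve otherwise. A factor of degree exactly $d-1$ escapes this test, and is excluded by varying $\rho$.

\subsubsection{Technical tools}
We borrow the following ideas.
\begin{itemize}
\item The congruence with $Z_k$ is classical \cite{Gos96}. Angl\`es \cite{Ang06} used it to study the unit roots of $L$-functions. The facts on $Z_k$ that we quote are due to Carlitz, Wan \cite{Wan96} and Sheats \cite{She98}.
\item Computing a Galois group from Newton polygons follows Schur and Coleman \cite{Col87}.
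\item Lemma \ref{lem:weil} is the multiplier argument from the theory of difference sets.
\item Lemma \ref{lem:sparse} combines a crude form of Loxton's theorem \cite{Lox72} with the proof of the BCH bound for cyclic codes. Loxton's theorem was applied to Hilbert irreducibility by Dvornicich and Zannier \cite{DZ07}.
\item The sieve is a second moment version of those of Gallagher \cite{Gal73} and Kowalski, with the exponents $k$ in the role of the sieving primes.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{sec:setup} describes the reductions of $L(\chi,u)$ and selects the exponents. Section \ref{sec:newton} computes the Newton polygons, and Section \ref{sec:sieve} carries out the sieve. We prove irreducibility in Section \ref{sec:irr} and the main theorem in Section \ref{sec:galois}.

Throughout, $d$ is large and implied constants may depend on $p$. We put $\mu=10^{-3}$ and $L=L(\chi,u)$. Polynomials in $u$, and their factors, have constant term $1$. The words \emph{discriminant} and \emph{Eisenstein} refer to their monic reciprocals.

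\section{Reduction modulo the primes above $p$}\label{sec:setup}

\subsection{Carlitz--Goss polynomials}
Let $s(k)$ be the sum of the digits of $k$ in base $p$. Summing monomials over $\F_p^a$ gives the following principle:
\begin{itemize}
\item[(V)] A product of fewer than $a(p-1)$ affine functions of the coefficients of $f$ has sum zero over $f\in A_a$.
\end{itemize}
Since $f^k$ is a product of $s(k)$ such functions, the series
\[Z_k(u)=\sum_{a\ge0}u^a\sum_{f\in A_a}f^k\qquad(k\ge1)\]
lies in $A[u]$.

\begin{lemma}\label{lem:goss}~
\begin{enumerate}
\item We have $\deg_uZ_k=\lfloor s(k)/(p-1)\rfloor$. The inverse roots of $Z_k$ are distinct and lie in $\F_p((1/t))$.
\item They are integral over $A$, of degree at most $k$ in $t$.
\item For $P\in\Pc_h$, the polynomial $Z_k\bmod P$ depends only on $k$ modulo $p^h-1$. The coefficients of $Z_{pk}$ are the $p$th powers of those of $Z_k$.
\end{enumerate}
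\end{lemma}
\begin{proof}
Part (1) is \cite[Theorems 1.1 and 1.4(a)]{She98} for $q=p$. Part (2) holds because the coefficient of $u^a$ has degree at most $ak$. Part (3) is clear.
\end{proof}

We write $\bar Z_k=Z_k\bmod Q$. By (3), this makes sense for all $k\in\Z$.

\subsection{Embeddings}
Let $E$ be obtained by adjoining $\zeta_p$ to the unramified extension of $\Q_p$ with residue field $\F_Q$. Put $\pi=\zeta_p-1$ and normalize $v(\pi)=1$. Since $v(p)=p-1\ge2$, we have $\Oc_E/\pi^2=\F_Q[\pi]/(\pi^2)$.

Call $k\in\Z$ \emph{admissible} if it is coprime to $N$. There is then an embedding $\iota_k:K\to E$ that fixes $\zeta_p$ and sends $\xi$ to the $k$th power of the Teichm\"uller character. We have
\begin{equation}\label{eq:red}
\iota_kL\equiv\iota_kL(\xi,u)\equiv\bar Z_k\pmod\pi.
\end{equation}

For $U\in E[u]$ with leading coefficient $\beta$, let $[U]\in\F_Q^\times$ be the residue of $\beta\pi^{-v(\beta)}$. Let $U^*$ be obtained from $U$ by replacing each inverse root $\alpha$ by $p/\alpha$, and then applying the automorphism $\zeta_p\mapsto\zeta_p^{-1}$ of $E$ over its maximal unramified subfield. Then
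\begin{equation}\label{eq:dual}
[U^*]=\pm[U]^{-1},\qquad\iota_{-k}F=(\iota_kF)^*,
\end{equation}
where $F\in K[u]$ is any factor of $L$ or of $L(\xi,u)$. The second identity expresses that $\bar\alpha=p/\alpha$.

\begin{lemma}\label{lem:weil}
Let $F\in K[u]$ be a factor of $L$ or of $L(\xi,u)$, with leading coefficient $\beta$. There is $y_F\in\F_Q^\times$ such that
\[[\iota_kF]^{p-1}=y_F^k\quad\text{for every admissible }k.\]
If moreover $\iota_k\beta\equiv b(1+\pi\eta)\pmod{\pi^2}$ with $b\in\F_Q^\times$ and $\eta\in\F_Q$, then $\eta^p-\eta\in\F_p$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the automorphism of $K$ with $\sigma\zeta_N=\zeta_N^p$ and $\sigma\zeta_p=\zeta_p$. It fixes every prime above $p$. As $\beta\bar\beta=p^{\deg F}$, the quotient $\sigma\beta/\beta$ is a unit whose conjugates all have modulus $1$. By Kronecker's theorem it is a root of unity. Since $N$ is even, it has the form $\xi(y_F)\zeta_p^j$. Under $\iota_k$, the map $\sigma$ becomes the Frobenius automorphism of $E$ that fixes $\pi$. Both claims follow.
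\end{proof}

\subsection{Admissible exponents}\label{subsec:adm}
The exponents that we use most are
\[k_m=p^{m+1}-p+1,\qquad\tilde k_m=(p-1)p^{\ell}-1,\qquad\text{where }\ell=d-1-m.\]
They satisfy $\tilde k_m\equiv-p^\ell k_m\pmod N$. By Lemma \ref{lem:goss}, $\deg Z_{k_m}=m$ and $\deg Z_{\tilde k_m}=\ell$.

Fix $Y\ge p^5$, and write $d=d_0d_1$, where $d_0$ is the largest divisor of $d$ with all prime factors at most $Y$. Let $\Dc_Y$ be the set of $d$ such that $d_0\le Y^Y$ and
\[\sum_{1<o\mid d_1}\frac1{\log o}+\sum_{\substack{\lambda\mid d-1\\\lambda>Y}}\frac1\lambda\le\frac1{4\log p}.\]
Here and below, $\lambda$ denotes a prime number.

\begin{lemma}\label{lem:adm}~
\begin{enumerate}
\item The lower density of $\Dc_Y$ tends to $1$ as $Y\to+\infty$.
\item Let $d\in\Dc_Y$. Consider $T\gg_Yd$ consecutive terms $m$ of an arithmetic progression of multiples of $d_0$, whose difference $M$ has no prime factor larger than $Y$. For at least $(3/4-o(1))T$ of them, $k_m$ is admissible and $\gcd(m,d-1)$ has no prime factor larger than $Y$.
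\end{enumerate}
\end{lemma}
\begin{proof}
(1) The mean of $\log d_0$ is $O(\log Y)$, and that of the second sum is $O(1/Y)$. For the first sum, let $\Omega(d,y)$ count the prime factors of $d$ up to $y$, with multiplicity. Apply Tur\'an's variance estimate at the points where $\log\log y=1.01^j$. It shows that $\Omega(d,y)\le1.1\log\log y$ for all $y>Y$, outside a set of $d$ whose upper density tends to $0$ as $Y\to+\infty$. For the remaining $d$, group the divisors $o$ by their largest prime factor $\lambda$, and put $j=\Omega(d,\lambda)$. The first sum is then at most
\[\sum_{j\ge1}\frac{2^j}{\max(e^{j/1.1},\log Y)},\]
which tends to $0$ since $e^{1/1.1}>2$.

(2) If $\lambda\mid\gcd(k_m,N)$, then $p^m\equiv(p-1)/p\pmod\lambda$. The order $o$ of this residue satisfies $1<o\mid d_1$, because $d\mid md_1$. Moreover $\lambda>o$ and $\lambda\mid p^o-(p-1)^o$. Hence each $o$ arises from at most $o\log p/\log o$ primes $\lambda$.

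If $\lambda$ divides both $k_m$ and $k_{m+Mj}$, then $o\mid Mj$, so $o\mid j$. Thus $\lambda$ excludes at most $T/o+1$ terms. A prime $\lambda>Y$ dividing $d-1$ excludes at most $T/\lambda+1$ terms. The claim follows, since $N(d-1)$ has $O(d/\log d)$ distinct prime factors.
\end{proof}

\section{Newton polygons}\label{sec:newton}

We now compute $\iota_kL$ modulo $\pi^2$ and deduce its factorization over $E$.

\subsection{The expansion to first order}
For $x\in\F_Q$ and $i\in\Z/d$, put $x_i=x^{p^i}$. For $j\in\Z$, let $\langle j\rangle\in[1,N]$ be its residue modulo $N$. The coefficient of $u^a$ in $\iota_kL$ modulo $\pi^2$ is
\begin{equation}\label{eq:ca}
c_a(k)=\sum_{f\in A_a}f(\theta)^{\langle k\rangle}+\pi\sum_{i\in\Z/d}\rho_i\sum_{f\in A_a}f(\theta)^{\langle k-p^i\rangle}f'(\theta_i).
\end{equation}

\begin{lemma}\label{lem:first}
Let $k$ be admissible and put $\delta=Q'(\theta)$.
\begin{enumerate}
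\item If $k$ is not a power of $p$ modulo $N$, then $c_a(k)=0$ for $a\ge d$. Moreover, $c_a(1)=0$ for $a>d$, and $c_d(1)=-\pi\rho\delta$.
\item For some $\eta\in\F_p$,
\[c_{d-1}(-1)=\delta^{-1}\big(1+\pi(\eta+D(\rho))\big),\quad\text{where}\quad D(\rho)=\sum_{i\ne0}\frac{\rho_i}{\theta_i-\theta_0}.\]
\item If $k=k_m$ with $2\le m\le d/4$, then
\[c_{d-1}(k)=\frac{\pi\delta^k\rho_{m+1}}{\theta_{m+1}-\theta_0},\qquad c_{d-1}(-k)=\pi\delta^{-k}\rho_1\left(\frac1{\theta_1-\theta_0}+\frac1{\theta_1-\theta_{m+1}}\right).\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $a\ge d$. By (V), the first sum in \eqref{eq:ca} vanishes. So does the term of index $i$, unless $\langle k-p^i\rangle$ equals $N$ or some $N-p^j$. The latter is impossible because $p-1\nmid k$. For $k=1$, only $i=0$ remains. This term vanishes for $a>d$ by (V). For $a=d$, it is $\pi\rho\sum_{f\ne Q}f'(\theta)=-\pi\rho\delta$.

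For the other parts, note that $f\mapsto z=f(\theta)/\delta$ identifies $A_{d-1}$ with $\{z:\tr z=1\}$. Indeed, Lagrange interpolation gives $f=\sum_jz_jQ/(t-\theta_j)$. It also gives
\[\frac{f'(\theta_i)}{f(\theta_i)}=\sum_{j\ne i}\frac{1+z_j/z_i}{\theta_i-\theta_j}.\]
Put $\Hc(x)=\sum_{\tr z=1}z^{-x}$. Then
\[\delta^{-k}c_{d-1}(k)=\Hc(-k)(1+\pi\eta)+\pi\sum_{i\ne j}\frac{\rho_i}{\theta_i-\theta_j}\Hc(-k+p^i-p^j),\]
where $\eta=\sum_{i\ne j}\rho_i/(\theta_i-\theta_j)\in\F_p$.

The indicator function of $\tr z=1$ is $-\sum_{a=1}^{p-1}(\tr z)^a$. For $0<x<N$, it follows that $\Hc(x)$ is the coefficient of $z^x$ in $\sum_{a=1}^{p-1}(z+z^p+\dots+z^{p^{d-1}})^a$. Thus $\Hc(x)=0$ if $s(x)\ge p$, and $\Hc(x)=1$ if $x$ has a single nonzero digit. In particular $\Hc(1)=1$ and $\Hc(\pm k_m)=0$. It remains to find the pairs $i\ne j$ that contribute. We use that $s(x)\equiv x\pmod{p-1}$; the congruences below are modulo $N$.
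\begin{itemize}
\item For the exponent $-1$, we need $1+p^i\equiv p^j+p^a$ for some $a$. This means that $j=0$.
\item For $-k_m$, we need $1+p^{m+1}+p^i\equiv p+p^j+p^a$ for some $a$. The left side has no carry, so $i=1$ and $j\in\{0,m+1\}$.
\item For $k_m$, we need $x+1+p^{m+1}+p^j\equiv p+p^i$ with $s(x)=p-2$. The left side is a sum of $p+1$ powers of $p$ and must have a carry, so $p$ of them coincide. Hence $x=(p-2)p^j$ with $j\in\{0,m+1\}$. Comparing digits leaves only $(i,j)=(m+1,0)$.\qedhere
\end{itemize}
\end{proof}

\subsection{The exponent $1$}

\begin{proposition}\label{prop:one}
For every $Q$ and $\rho$, we have $\iota_1L=WT$ in $\Oc_E[u]$. Here $W$ is Eisenstein of degree $d$ with $[W]=-\rho\delta$, and $T^*$ has degree $d-1$, has unit inverse roots, and reduces to $\bar Z_{-1}$.
\end{proposition}
\begin{proof}
We have $\iota_1L\equiv Z_1=1\pmod\pi$. By Lemma \ref{lem:first}(1) and $n<2d$, the Newton polygon starts with the segment from $(0,0)$ to $(d,1)$. This gives $W$. By Lemma \ref{lem:first}(2), $\bar Z_{-1}$ has degree $d-1$. As $W^*\equiv1\pmod\pi$, the claim on $T$ follows from \eqref{eq:red} and \eqref{eq:dual}.
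\end{proof}

\subsection{The exponents $k_m$}
Call $Q$ \emph{regular} if, for every $m\in[\mu d,2\mu d]$, it divides neither $t^{p^{m+1}}-2t^p+t$ nor the leading coefficients and discriminants of $Z_{k_m}$ and $Z_{\tilde k_m}$. By Lemma \ref{lem:goss}, all but $O(d^3p^{(1-\mu)d})$ primes in $\Pc_d$ are regular.

\begin{proposition}\label{prop:km}
Let $Q$ be regular, let $m\in[\mu d,2\mu d]$ with $k=k_m$ admissible, and put $\ell=d-1-m$. Then $\iota_kL=T_0T_1W_0W_1W_2$ in $\Oc_E[u]$, where:
\begin{enumerate}
\item $T_0$ and $T_1^*$ have degrees $m$ and $\ell$, have unit inverse roots, and reduce to $\bar Z_k$ and $\bar Z_{-k}$. Both $T_0$ and $T_1$ split over an unramified extension of $E$.
\item $W_0$ and $W_1^*$ are Eisenstein of degrees $\ell$ and $m$, and $W_2$ is linear.
\item $[W_0]\rho^{-p^{m+1}}$ and $[W_1]\rho^p$ do not depend on $\rho$.
\item If $p\mid\ell$, the discriminant of $W_0$ has valuation $\ell$ for all but at most $p$ values of $\rho$.
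\end{enumerate}
\end{proposition}
\begin{proof}
Write $\iota_kL=T_0WT_1$, according as the inverse roots have valuation $0$, strictly between $0$ and $p-1$, or $p-1$. Regularity, \eqref{eq:red} and \eqref{eq:dual} give (1), and hence $\deg W=d$.

We have $T_1\equiv1\pmod{\pi^2}$ and $W\equiv1\pmod\pi$, and the leading coefficient of $T_0$ is a unit. By Lemma \ref{lem:first}, $W\bmod\pi^2$ therefore has degree $d-1-m=\ell$. Since $d<2\ell$, the Newton polygon of $W$ starts with the segment from $(0,0)$ to $(\ell,1)$. Thus $W=W_0W'$, with $W_0$ Eisenstein of degree $\ell$ and $\pi[W_0][T_0]=c_{d-1}(k)$.

Now consider $\iota_{-k}L$. The inverse roots of $T_0^*W_0^*$ have valuation greater than $1$, so this factor is $1$ modulo $\pi^2$. By Lemma \ref{lem:first} and regularity, $W'^*\bmod\pi^2$ has degree $d-1-\ell=m$. As $\deg W'=m+1$, we get $W'=W_1W_2$ as in (2), with $\pi[W_1^*][T_1^*]=c_{d-1}(-k)$. Part (3) now follows from Lemma \ref{lem:first}(3).

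For (4), it suffices to show that the coefficient of $u^{\ell-1}$ in $W_0$ has valuation $1$. Indeed, since $p\mid\ell$, the derivative of the reciprocal polynomial then has valuation $1$ at each of its roots.

Write $W_0\equiv1+\pi V\pmod{\pi^2}$, so that $\iota_kL\equiv T_0W'+\pi\bar Z_kV$. Note that $\deg(T_0W')<d-2$. If $V$ has no term in $u^{\ell-1}$, then $c_{d-2}(k)=\pi C\rho_{m+1}$, with $C$ independent of $\rho$. On the other hand, \eqref{eq:ca} and (V) give $c_{d-2}(k)=\pi(C_1\rho_{m+1}+C_2\rho_{m+2})$, where $C_1$ is independent of $\rho$ and
\[C_2=\sum_{f\in A_{d-2}}f'(\theta_{m+2})\prod_{i\in I}f(\theta_i)^{p-1},\qquad I=(\Z/d)\setminus\{0,m+1\}.\]
It remains to see that $C_2\ne0$. The values $f(\theta_i)$, $i\in I$, are affine coordinates on monic polynomials of degree $d-2$, with origin $f_I=\prod_{i\in I}(t-\theta_i)$. Expand $f'(\theta_{m+2})$ in these coordinates. The linear terms contribute nothing, by (V) and $f(\theta_i)^p=f(\theta_{i+1})$. The constant term is $f_I'(\theta_{m+2})\ne0$.

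Finally, up to sign, $\sum_f\prod_{i\in I}f(\theta_i)^{p-1}$ is the coefficient of $\prod_jx_j^{p-1}$ in $\prod_{i\in I}\big(\sum_{j=0}^{d-3}\theta_i^jx_j\big)^{p-1}$. The general linear group acts on the top degree part of $\F_Q[x_j]/(x_j^p)$ by $\det^{p-1}$. So this coefficient is the $(p-1)$th power of a nonzero Vandermonde determinant.
\end{proof}

\section{A sieve for Carlitz--Goss polynomials}\label{sec:sieve}

In this section, we show that for most $Q$ some of the $\bar Z_{k_m}$ have no small factor.

\subsection{Galois groups over $\F_p(t)$}

\begin{lemma}\label{lem:mono}
Let $m$ be large and divisible by $pk_1k_4$. Then $Z_{k_m}$ has Galois group $\Sf_m$ over $\F_p(t)$. If $m'\le m-(\log m)^2$ is another such integer, then $Z_{k_m}Z_{k_{m'}}$ has Galois group $\Sf_m\times\Sf_{m'}$.
\end{lemma}
\begin{proof}
Let $j\in\{0,1,4\}$ and $P\in\Pc_{m-j}$. We have $k_m-k_j=p^{j+1}(p^{m-j}-1)$. Separating the multiples of $P$ from the other polynomials gives
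\[Z_{k_m}\equiv Z_{k_j}\cdot(1-P^{k_j}u^{m-j})\pmod{P^{p^{j+1}}}.\]
For large $m$, the polynomial $Z_{k_j}\bmod P$ is separable of degree $j$. As $k_j<p^{j+1}$, the Newton polygon at $P$ ends with the segment from $(j,0)$ to $(m,k_j)$. Moreover $\gcd(k_j,m-j)=1$, since $k_0=1$, $k_1k_4\mid m$ and $k_4$ is odd. So inertia fixes $j$ roots and is transitive on the others. For $j=1,4$, it is tame, hence generated by an $(m-j)$-cycle.

The group is thus doubly transitive and contains a cycle with four fixed points. A primitive group that contains a cycle with at least three fixed points contains the alternating group \cite[Corollary 1.3]{Jon14}. One of our two cycles is odd, so the group is $\Sf_m$.

The discriminant of $Z_{k_{m'}}$ has degree at most $m^2p^{m'+1}$, so we may choose the primes $P$ not dividing it. The subgroup fixing the roots of $Z_{k_{m'}}$ then projects onto a normal subgroup of $\Sf_m$ containing an odd permutation. This subgroup is $\Sf_m$.
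\end{proof}

\subsection{The sieve}

\begin{lemma}\label{lem:cheb}
Let $F\in A[X]$ be monic, with discriminant $\Delta\ne0$ and Galois group $\Gamma$, and split over $\F_p((1/t))$. For every complex representation $V$ of $\Gamma$,
\[\frac1{|\Pc_d|}\sum_{Q\in\Pc_d,\ Q\nmid\Delta}\tr(\Frob_Q\mid V)=\dim V^\Gamma+O\big(\dim V\,(1+\deg\Delta)\,p^{-d/2}\big).\]
\end{lemma}
\begin{proof}
The splitting field is geometric and unramified at infinity. The permutation representation on the roots is faithful, so the invariants of each nontrivial ramification group have codimension at least $1$ in it. Its Artin conductor divides $\Delta$. Hence the conductor of $V$ has degree at most $\dim V\deg\Delta$. The estimate follows from Weil's Riemann hypothesis for Artin $L$-functions \cite[Chapter 9]{Ros02}.
\end{proof}

\begin{proposition}\label{prop:sieve}
Let $0<\eps<\mu^2$, let $d\to+\infty$ in $\Dc_Y$, and let $I\subset[\mu d,2\mu d]$ be an interval of length $\mu d/10$. For all $Q\in\Pc_d$ outside a proportion $O_Y(1/\log(1/\eps))+o(1)$, there is $m\in I$ such that $k_m$ is admissible and $\bar Z_{k_m}$ has no nonconstant factor of degree at most $\eps d$ over $\F_Q$.
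\end{proposition}
\begin{proof}
By Lemma \ref{lem:adm}, there are $\gg_Yd$ multiples $m\in I$ of $d_0pk_1k_4$ with $k_m$ admissible. For each of them, let $X_m(Q)$ be $1$ if $\bar Z_{k_m}$ is a product of two irreducibles of degrees $a$ and $m-a$ with $\eps d<a<m/2$, and $0$ otherwise. These cycle types have density
\[w_m=\sum_{\eps d<a<m/2}\frac1{a(m-a)}\asymp\frac{\log(1/\eps)}d\]
in $\Sf_m$. Hence $w=\sum_mw_m\gg_Y\log(1/\eps)$.

The indicator function of the $a$-cycles in $\Sf_a$ is $a^{-1}\sum_i(-1)^i\tr(\,\cdot\mid\wedge^i\mathrm{Std})$, where $\mathrm{Std}$ is the standard representation. Inducing from $\Sf_a\times\Sf_{m-a}$ expresses the indicator function of our cycle types as $\sum_Vb_V\tr(\,\cdot\mid V)$, with $\sum|b_V|\dim V\le m4^m$. By Lemmas \ref{lem:goss} and \ref{lem:cheb}, the means of $X_m$ and $X_mX_{m'}$ therefore equal the corresponding densities in the Galois groups, up to $O(p^{-d/4})$.

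If $|m-m'|\ge(\log d)^2$, the joint density is $w_mw_{m'}$ by Lemma \ref{lem:mono}. F\kern0pt or the $O(d(\log d)^2)$ other pairs with $m\ne m'$, Goursat's lemma shows that the group has index at most $2$ in $\Sf_m\times\Sf_{m'}$. The joint density is then at most $2w_mw_{m'}$. Thus $\sum X_m$ has mean $w+o(1)$ and variance at most $w+o(1)$. We conclude by Chebyshev's inequality.
\end{proof}

\section{Irreducibility}\label{sec:irr}

Suppose that $L=L_1L_2$ is a nontrivial factorization over $K$. By Proposition \ref{prop: one}, we may assume that $\iota_1L_1$ contains the Eisenstein factor. Then
\[1\le r:=\deg L_2\le d-1,\]
and the inverse roots of $\iota_{-1}L_2$ are units. We treat three ranges of $r$, after a counting lemma.

\subsection{Relations between exponents}
Say that $\kappa_1,\dots,\kappa_J\ge1$ are \emph{$r$-linked at $Q$} if there is $y\in\F_Q^\times$ such that each $\bar Z_{\kappa_i}$ has a factor of degree $r$ whose leading coefficient $b_i$ satisfies $b_i^{p-1}=y^{\kappa_i}$.

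\begin{lemma}\label{lem:count}
Let $r\ge1$ and $n_i=\deg Z_{\kappa_i}$. Suppose that $\sum a_i\kappa_i=0$, with $a_i\in\Z$ and $a_1\ne0$. Suppose also that there is $h$ with $p^h>2\sum_{i\ge2}n_i\kappa_i$ such that $Z_{\kappa_1}\bmod P$ has degree less than $r$ for every $P\in\Pc_h$. Then the number of primes $Q$ at which the $\kappa_i$ are $r$-linked is at most
\[(p-1)r\sum_i|a_i|\kappa_i\cdot\prod_i\binom{n_i}r.\]
\end{lemma}
\begin{proof}
For each $i$, let $\beta_i$ run over the $\binom{n_i}r$ products of $r$ inverse roots of $Z_{\kappa_i}$. By symmetry,
\[\Pi=\prod_{(\beta_i)}\Big(\prod_{a_i>0}\beta_i^{(p-1)a_i}-\prod_{a_i<0}\beta_i^{-(p-1)a_i}\Big)\]
lies in $A$. It is divisible by every $Q$ in question. By Lemma \ref{lem:goss}, its degree is at most the stated bound.

The product of the primes in $\Pc_h$ has degree at least $p^h/2$. So one of them, say $P$, divides none of the leading coefficients of the $Z_{\kappa_i}$ with $i\ge2$. At a place above $P$, every $\beta_1$ has positive valuation, while the other $\beta_i$ are units. Hence $\Pi\ne0$.
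\end{proof}

\subsection{Factors of degree at most $(1-\eps)d$}
Let $\beta$ be the leading coefficient of $L_2$, and let $\Sigma$ be the set of admissible $k\in\Z$ such that $\iota_k\beta$ is a unit. It contains $-1+N\Z$. By \eqref{eq:red} and Lemma \ref{lem:weil}, any positive elements of $\Sigma$ are $r$-linked at $Q$. In particular, they satisfy $s(k)\ge r(p-1)$.

\begin{lemma}\label{lem:sparse}
There is an integer $R$, depending only on $p,d,r$, with $0\le R-r\ll d/\log d$ and the following property. If a two-sided arithmetic progression meets $\Sigma$, then so do any $p^R$ of its consecutive terms.
\end{lemma}
\begin{proof}
Write $\beta=\sum_{i=0}^{p-2}\beta_i\zeta_p^i$ with $\beta_i\in\Z[\zeta_N]$. The conjugates of $\sum\beta_i$ have modulus $O(p^{r/2})$, and $\sum\beta_i\equiv\beta\pmod\pi$. Let $z$ generate $\F_Q^\times$, and write $\sum\beta_i=F(\xi(z))$ with $F\in\Z[X]$. Let $C$ be the remainder of
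\[F(X)\prod_{\lambda\mid N}(1-X^{N/\lambda})\]
modulo $X^N-1$. It vanishes at the imprimitive $N$th roots of unity.

By Parseval's identity, the sum of the squares of the coefficients of $C$ is $O(4^{\omega(N)}p^r)$, where $\omega(N)\ll d/\log d$ is the number of primes dividing $N$. So $C$ has at most $p^R$ terms, for a suitable $R$.

In $\F_Q$, we have $C(z^k)\ne0$ if and only if $k\in\Sigma$. Along a progression, $C(z^k)$ is a sum of at most $p^R$ geometric sequences. By Vandermonde's determinant, it vanishes identically if it vanishes at $p^R$ consecutive terms.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
A factor of degree $r\le(1-\eps)d$ cannot contain the Eisenstein factor, so we may take it to be $L_2$. We produce exponents that are $r$-linked at $Q$ and belong to a short list depending only on $p,d,r,\eps$.

\emph{The case $r\le d/100$.} Choose a prime $h\in[d/50,3d/100]$ not dividing $d$. As $\gcd(p^h-1,N)=p-1$, the progression $p-2+(p^h-1)\Z$ meets $-1+N\Z$. By Lemma \ref{lem:sparse}, $\Sigma$ contains
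\[\kappa_1=p-2+(p^h-1)j\quad\text{and}\quad\kappa_2,\qquad\text{with }1\le j,\kappa_2\le p^R.\]
Modulo each $P\in\Pc_h$, we have $Z_{\kappa_1}\equiv Z_{p-2}=1$. Lemma \ref{lem:count} with $(a_1,a_2)=(\kappa_2,-\kappa_1)$ leaves $O(d\kappa_1^2\kappa_2^2)$ primes $Q$. Summing over $j$, $\kappa_2$ and $r$ gives $O(p^{d/2})$.

\emph{The case $d/100<r\le(1-\eps)d$.} Fix $J$ with $(1-\eps)J/(J-1)\le1-\eps/2$. Let $B=\lfloor\gamma d\rfloor$, where $0<\gamma<1/800$ is small in terms of $\eps$. Put
\[w=1+p+\dots+p^{B-1},\qquad h_i=R+9iB\quad(1\le i\le J).\]
By Lemma \ref{lem:sparse}, $\Sigma$ contains integers $\kappa_i=p^{h_i}w+x_i$ with $0\le x_i<p^R$. Since $s(\kappa_i)\ge r(p-1)$, we have
\begin{equation}\label{eq:defect}
s(p^R-1-x_i)\le B+(p-1)(R-r)\le2B.
\end{equation}
There are thus at most $\binom{2d}{2B}$ possibilities for $x_i$. Also $n_i\le r+2B$, so $\binom{n_i}r\le\binom{2d}{2B}$.

Let $X=p^{R+10JB}$, an upper bound for the $\kappa_i$. By Siegel's lemma, there is a nontrivial relation $\sum a_i\kappa_i=0$ with $|a_i|\le(JX)^{1/(J-1)}$. Let $i$ be the largest index with $a_i\ne0$. We check that Lemma \ref{lem:count} applies to $\kappa_i,\kappa_{i-1},\dots,\kappa_1$, in this order.

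Divide the lowest $8B\le R$ digits of $x_i$ into eight blocks of length $B$. By \eqref{eq:defect}, one block has at most $B/4$ digits different from $p-1$. Let $b\le7B$ be its starting position. Adding $p^bw$ to $x_i$ causes at least $3B/4$ carries, so
\[s(x_i+p^bw)\le R(p-1)+B-\tfrac34B(p-1)\le R(p-1)-\tfrac12B<r(p-1).\]
Take $h=h_i-b$. Then $\kappa_i\equiv x_i+p^bw\pmod{p^h-1}$, so $Z_{\kappa_i}$ has degree less than $r$ modulo every $P\in\Pc_h$. Moreover $p^h\ge p^B\kappa_{i'}$ for $i'<i$, as required.

The total number of primes $Q$ obtained is
\[\ll_\eps d^2\binom{2d}{2B}^{2J}X^{J/(J-1)}.\]
This is $O_\eps(p^{(1-\eps/4)d})$ if $\gamma$ is small enough.
\end{proof}

\subsection{Factors of degree $d-1$}

\begin{proposition}\label{prop:top}
For every $Q$, the case $r=d-1$ occurs for $O(p^{d/2})$ values of $\rho$.
\end{proposition}
\begin{proof}
In this case $\iota_1L_1=W$. The inverse roots of $W^*$ have valuation $p-1-1/d>1$, so $\iota_{-1}L_2\equiv\iota_{-1}L\pmod{\pi^2}$. By Lemmas \ref{lem:weil} and \ref{lem:first}(2), $D(\rho)^p-D(\rho)\in\F_p$. This leaves at most $p^2$ values for $D(\rho)$.

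Extend the scalars of the $\F_p$-linear map $D$ to $\F_Q$, and use the coordinates $\rho_i$. Its matrix has off-diagonal entries $1/(\theta_i-\theta_j)$, so it contains a nonsingular Cauchy matrix of size $\lfloor d/2\rfloor$. Hence $D$ has rank at least $\lfloor d/2\rfloor$.
\end{proof}

\subsection{The remaining factors}

\begin{proposition}\label{prop:irr}
When $d\to+\infty$ in $\Dc_Y$, the polynomial $L$ is irreducible over $K$ with probability tending to $1$.
\end{proposition}
\begin{proof}
Fix a small $\eps\in(0,\mu^2)$. By Propositions \ref{prop:small} and \ref{prop:top}, we may assume that $r'=d-1-r$ satisfies $1\le r'\le\eps d$. We may also assume that $Q$ is regular.

\emph{Step 1.} We claim that, outside $O(p^{d/2})$ values of $\rho$,
\begin{equation}\label{eq:wild}
W_0W_1W_2\mid\iota_{k_m}L_1\quad\text{for all }m\in[\mu d,2\mu d]\text{ with }k_m\text{ admissible}.
\end{equation}

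By Proposition \ref{prop:one}, $\iota_1L_1=WU$, where $U$ is a factor of $T$ of degree $r'$. So the pair $([\iota_1L_1]/\rho,[\iota_1L_2])$ is determined up to signs by $Q$ and by a choice of $r'$ inverse roots of $\bar Z_{-1}$.

Let $k=k_m$, and choose $i\in\{1,2\}$ such that $\iota_kL_i$ does not contain $W_2$. Then
\[\iota_kL_i=U_0U_1W_0^{e_0}W_1^{e_1},\qquad U_0\mid T_0,\quad U_1\mid T_1,\quad e_0,e_1\in\{0,1\}.\]
Both $L_1$ and $L_2$ have degree at most $(1+\eps)d$. The one that contains $W_0$ therefore contains at most $4\mu d$ inverse roots of $T_1$. Consequently, the reductions of $U^*$, $U_0$ and $U_1^*$ range over a set that is independent of $\rho$ and has size
\[\ll2^m\Big(\sum_{j\le4\mu d}\binom dj\Big)^2\ll p^{d/4}.\]

Fix these reductions, as well as $m,i,e_0,e_1$. By Lemma \ref{lem:weil}, $[\iota_kL_i]^{p-1}=[\iota_1L_i]^{k(p-1)}$. By Proposition \ref{prop:km}(3), this prescribes the value of $\rho^{(p-1)a}$, where
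\[a=\begin{cases}k-e_0p^{m+1}+e_1p&\text{if }i=1,\\ e_0p^{m+1}-e_1p&\text{if }i=2.\end{cases}\]
We have $a\ne0$ unless $i=2$ and $e_0=e_1=0$, which is \eqref{eq:wild}. When $a\ne0$, there are $O(p^m)$ solutions $\rho$. This proves the claim.

\emph{Step 2.} Apply Proposition \ref{prop:sieve} to the three intervals
\[[\mu d,1.1\mu d],\qquad[1.2\mu d,1.3\mu d],\qquad[1.4\mu d,1.5\mu d].\]
Outside a proportion $O_Y(1/\log(1/\eps))+o(1)$ of the $Q$, it provides integers $m_1<m_2<m_3$.

Let $k=k_{m_i}$. By \eqref{eq:wild}, $\iota_kL_1=W_0W_1W_2U$, where $U$ divides $T_0T_1$ and has degree $r'$. As $\bar Z_k$ has no nonconstant factor of degree at most $\eps d$, we get $U\mid T_1$. So the reduction of $U^*$ is a factor of $\bar Z_{-k}$ of degree $r'$.

The degree of $L(\xi,u)$ is $d-1=\deg\bar Z_k+\deg\bar Z_{-k}$. Hence \eqref{eq:red} and \eqref{eq:dual} give $[\iota_kL(\xi,u)]=\pm[T_0T_1]$. Since $\iota_kL_2=T_0T_1/U$, Lemma \ref{lem:weil} yields
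\[[U^*]^{p-1}=y^{-k},\qquad\text{where }y=y_{L(\xi,u)}/y_{L_2}.\]
Put $\ell_i=d-1-m_i$ and apply the $p^{\ell_i}$th power map. We find that the three exponents $\kappa_i=\tilde k_{m_i}=(p-1)p^{\ell_i}-1$ are $r'$-linked at $Q$.

\emph{Step 3.} These exponents satisfy $\sum a_i\kappa_i=0$, with
\[a_1=p^{\ell_2-\ell_3}-1,\qquad a_2=1-p^{\ell_1-\ell_3},\qquad a_3=-a_1-a_2.\]
We have $|a_i|\le p^{\mu d/2}$ and $\kappa_i\le p^{(1-\mu)d}$. Modulo every prime of degree $\ell_1$, we have $Z_{\kappa_1}\equiv Z_{p-2}=1$. As $\ell_1-\ell_2\ge\mu d/10$, Lemma \ref{lem:count} applies with $h=\ell_1$. Summing over $r'$ and the $m_i$ leaves
\[\ll d^5\binom d{\lfloor\eps d\rfloor}^3p^{(1-\mu/2)d}\]
primes $Q$. This is $o(|\Pc_d|)$ if $\eps$ is small.

Thus $L$ is reducible with probability $O_Y(1/\log(1/\eps))+o(1)$, and we let $\eps\to0$.
\end{proof}

\section{Galois groups}\label{sec:galois}

\subsection{Proof of Theorem \ref{thm:main}}
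We first let $d\to+\infty$ in $\Dc_Y$, with $Y$ fixed. We may assume that $Q$ is regular and, by Proposition \ref{prop:irr}, that $G=G(\chi)$ is transitive.

\subsubsection{Choice of the exponent}
Let $M=d_0\prod_{\lambda\le Y}\lambda$. We choose a class of integers $m$ modulo $M$ such that $d_0\mid m$ and:
\begin{itemize}
\item for $\lambda\le Y$ other than $p$, $m\equiv1\pmod\lambda$ if $\lambda\mid d-1$, and $m\equiv0\pmod\lambda$ otherwise;
\item $m\not\equiv0,d-1\pmod p$ if $p\nmid d$.
\end{itemize}
Then $\ell=d-1-m$ is coprime to $M$. By Lemma \ref{lem:adm}, this class contains two consecutive terms $m,m+M\in[\mu d,2\mu d]$ that are coprime to $d-1$ and give admissible exponents.

Let $I\le G$ be an inertia group at the prime defined by $\iota_{k_m}$. By Proposition \ref{prop:km}, it has two orbits $\Omega_0$ and $\Omega_1$, of coprime sizes $\ell$ and $m$, and it fixes all the other roots.

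\subsubsection{Primitivity}
Suppose that $G$ has blocks of size $b$, with $1<b<n$. As $n$ is odd, $b\le n/3<\ell$. So $\Omega_0$ meets several blocks, which $I$ permutes transitively. None of these contains a fixed point of $I$. Their union is therefore $\Omega_0$ or $\Omega_0\cup\Omega_1$. The second case is impossible, because $\gcd(d-1,n)=1$. Thus $b\mid\ell$.

The same argument with $m+M$ gives $b\mid\ell-M$. This contradicts $\gcd(\ell,M)=1$.

\subsubsection{The alternating group}
Since $p\nmid\ell$, the group $I$ acts on $\Omega_0$ through a cyclic group of order $\ell$. The number of orbits of the kernel of this action on $\Omega_1$ divides both $\ell$ and $m$. So the kernel is transitive on $\Omega_1$, and it fixes all the other roots.

By Marggraf's theorem \cite[Theorem 13.5]{Wie64}, a primitive group of degree $n$ contains $\Af_n$ if it has a subgroup that is transitive on $m$ points and fixes the rest, with $1<m<n/2$. Hence $G\ge\Af_n$.

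\subsubsection{The sign}
Let $d\not\equiv0,1\pmod p$. If $d$ is even, we keep the same $m$. Then $p\nmid m\ell$, so $I$ is generated by the product of an $\ell$-cycle and an $m$-cycle. This permutation is odd, because $\ell+m=d-1$ is odd.

If $d$ is odd, we use Lemma \ref{lem:adm} to choose instead $m\in[\mu d,2\mu d]$ with $d_0\mid m$, $m\equiv d-1\pmod p$ and $k_m$ admissible. Then $p\mid\ell$ and $p\nmid m$. By Proposition \ref{prop:km}, the discriminants of $T_0$ and $T_1$ have even valuation, and that of $W_1$ has valuation congruent to $m-1$ modulo $2$. For all but at most $p$ values of $\rho$, that of $W_0$ has valuation $\ell$. The discriminant of $\iota_{k_m}L$ then has valuation congruent to $d-2$ modulo $2$, so it is not a square.

In both cases, $G=\Sf_n$ with probability tending to $1$.

\subsubsection{The set $\Dc$}
Let $f(d)$ be the probability that the conclusion asserted for $d$ fails. We have shown that $f(d)\to0$ along each $\Dc_Y$. By Lemma \ref{lem:adm}(1), the set $\{d:f(d)>\gamma\}$ has density $0$ for every $\gamma>0$. A diagonal argument gives a set $\Dc$ of density $1$ along which $f(d)\to0$.\qed

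\subsection{Proof of Corollary \ref{cor:LI}}
Assume that $G\ge\Af_n$. As $\Af_n$ is perfect, the Galois group over $\Q^{\mathrm{ab}}$ also contains it, and is $(n-2)$-transitive. So for $j\le n-2$, the root $\alpha_j$ has degree $n-j+1$ over $\Q^{\mathrm{ab}}(\alpha_1,\dots,\alpha_{j-1})$. This proves (1).

For (2), the vectors $(a_j)\in\Q^n$ with $\sum a_j\vartheta_j\in\Q$ form an $\Af_n$-submodule. If it is nonzero, it contains either the constant vectors or the vectors of sum zero. In the second case, all the $\alpha_j$ would have the same valuation under $\iota_1$, contrary to Proposition \ref{prop:one}. In the first case, that proposition gives $1+(d-1)(p-1)=n(p-1)/2$, which forces $p=3$.\qed

\end{document}
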